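\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{remark}
\newtheorem{remark}{Remark}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Obig}{{\mathcal O}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\Id}{{\rm Id}}

\title{Sharp Herman Theory in Finite Smoothness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, for all $\delta\ge0$ and $r>2+\delta$, a $C^r$-smooth circle diffeomorphism with rotation number in
Diophantine class $D_\delta$ is $C^{r-1-\delta}$-smoothly conjugate to a rigid rotation, integer exponents being
understood in Zygmund's sense. For each $r>2$ we also find the necessary and sufficient condition on the rotation
number for the conjugacy to be always $C^1$-smooth, and the one for it to be always absolutely continuous. The main
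tool is a Denjoy-type inequality of arbitrary order.
\end{abstract}

\section{Introduction}

For $\delta\ge0$, the Diophantine class $D_\delta$ consists of the irrational numbers $\rho$ with
$\inf_{p/q}q^{2+\delta}|\rho-p/q|>0$. We measure smoothness in the H\"older--Zygmund classes $\Lambda^s$. For
non-integer $s$ this is just $C^s$. For integer $s$ it means that the derivative of order $s-1$ is continuous and
satisfies Zygmund's condition, so that $\Lambda^s\supset C^{s-1+{\rm Lip}}\supset C^s$. All diffeomorphisms below
preserve orientation. Our first result is

\begin{theorem}\label{th:1}
Let $\delta\ge0$ and $r>2+\delta$. Every $\Lambda^r$-smooth circle diffeomorphism with rotation number
$\rho\in D_\delta$ is $\Lambda^{r-1-\delta}$-smoothly conjugate to the rigid rotation by angle $\rho$. For every
irrational $\rho\notin D_\delta$ this statement is false.
\end{theorem}

The second result concerns the critical case $\delta=r-2$, in which Diophantine classes are too coarse. Let
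$p_n/q_n$ be the convergents of $\rho$, and put $\Delta_n=|q_n\rho-p_n|$, $\theta_n=\Delta_{n+1}/\Delta_n$. Given
$r=2+\alpha>2$, we call a sequence of positive numbers $b_n\to0$ {\em admissible} if
\begin{equation}\label{eq:adm}
b_{n+1}\le b_n\sqrt{\theta_n^2+b_n^{2\alpha}}\qquad\text{for all large }n.
\end{equation}
For $\varkappa=1,2$ we write $\rho\in\HH^\varkappa_r$ if $\sum_n(b_n^\alpha/\theta_n)^\varkappa<\infty$ for every
admissible sequence.

\begin{theorem}\label{th:2}
Let $r>2$, and let $\rho$ be irrational.

{\rm(a)} All $\Lambda^r$-smooth circle diffeomorphisms with rotation number $\rho$ are $C^1$-smoothly conjugate to
the rigid rotation if and only if $\rho\in\HH^1_r$. If $\rho\notin\HH^1_r$, one of them is not even bi-Lipschitz
conjugate to it.

{\rm(b)} For all these diffeomorphisms the conjugacy and its inverse are absolutely continuous if and only if
$\rho\in\HH^2_r$. If $\rho\notin\HH^2_r$, the conjugacy is singular for one of them.
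\end{theorem}

The sequence $b_n=\Delta_n$ is admissible, so $\rho\in\HH^1_r$ implies $\sum q_{n+1}/q_n^{r-1}<\infty$. This is the
condition suggested by the linearized equation. It turns out to be insufficient even for absolute continuity
(Remark~\ref{rem:gap}).

The global theory is due to M.~Herman \cite{H} and J.-C.~Yoccoz \cite{Y}; see \cite{EFK} for a survey.
Y.~Katznelson and D.~Ornstein \cite{KO1} obtained a $C^{r-1-\delta-\eps}$-smooth conjugacy for all $r>2+\delta$ and
$\eps>0$, and gave examples showing that the exponent $r-1-\delta$ cannot be exceeded. Following the work of
K.~Khanin and Ya.~Sinai \cite{SK}, the $\eps$ was removed by K.~Khanin and A.~Teplinsky \cite{KT} for $r\le3$ and by
A.~Teplinsky \cite{T} for $0<\delta<1$, in both cases with $2+\delta<r<3+\delta$. As far as we know, these were the
only global results with the exact exponent. (For local ones, with $\rho$ of bounded type, see \cite{H2}.)
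Theorem~\ref{th:1} covers the whole range; its converse part is in the spirit of the examples in \cite{KO1}.

Theorem~\ref{th:2} is a finitely smooth counterpart of Yoccoz's theorem \cite{Y2} that global analytic linearization
is governed by a recursively defined condition $\HH$, which is stronger than Brjuno's. Sufficient conditions for a
$C^1$-smooth or absolutely continuous conjugacy near smoothness $C^2$ are given in \cite{KO2,TXL,LW}. We do not
consider $r\le2$. For integer $r$ our counterexamples belong to $\Lambda^r$, and we do not claim that the conditions
of Theorem~\ref{th:2} are necessary in the smaller class $C^r$.

Our approach is to compare long iterates with compositions of polynomials, which are holomorphic in a disc much
larger than a fundamental segment. We then estimate the derivative of an iterate in a metric built from several
consecutive returns of a point. This metric is an interpolating vector field in the sense of V.~Gelfreich and
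A.~Vieiro \cite{GV}, who introduced such fields for near-identity maps. Apart from Denjoy's theory and standard
properties of $\Lambda^s$, the paper is self-contained.

\section{Polynomial tools}

Throughout the paper
$$
r=2+\alpha,\qquad \beta=\tfrac12\min\{\alpha,1\},\qquad \gamma=\beta/(1+\beta).
$$
Circle maps are identified with their lifts to $\R$. We write $a\asymp b$ if $a=\Obig(b)$ and $b=\Obig(a)$.

We use the following standard facts (see, e.g., \cite{Tr,Z}). A continuous periodic function belongs to $\Lambda^s$
if and only if its differences of some fixed order $N>s$ with step $t$ are $\Obig(t^s)$. Equivalently, its
Littlewood--Paley blocks at frequencies $\asymp2^\nu$ are $\Obig(2^{-\nu s})$. Such a function is within
$\Obig(|J|^s)$ of a polynomial of degree at most $s$ on each segment $J$. For $s>1$, the inverse of a
$\Lambda^s$-smooth diffeomorphism is $\Lambda^s$-smooth.

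Let $T$ be a $\Lambda^r$-smooth circle diffeomorphism; in particular $T\in C^{2+\beta}$. Given a point $x$ and a
scale $d>0$, put $x_i=T^ix$, $d_i=(T^i)'(x)\,d$, and
$$
\varphi_i(z)=\frac{T(x_i+d_iz)-x_{i+1}}{d_{i+1}},\qquad
\Phi_j(z)=\varphi_{j-1}\circ\dots\circ\varphi_0(z)=\frac{T^j(x+dz)-x_j}{d_j}.
$$
These maps fix $0$ with derivative $1$. With $g_j=(T^j)''/(T^j)'$ we have
$$
a_i:=\tfrac12\varphi_i''(0)=\Obig(d_i),\qquad A_j:=\sum_{i<j}a_i=\tfrac12\Phi_j''(0)=\tfrac12\,d\,g_j(x).
$$

\begin{lemma}\label{lem:step}
For all real $z\ne0$,
$$
\frac1{\varphi_i(z)}=\frac1z-a_i+\Obig(d_i^{1+\beta}|z|^\beta).
$$
\end{lemma}
\begin{proof}
We have $\varphi_i(z)/z\asymp1$. If $d_i|z|\ge1$, then $1/\varphi_i(z)$, $1/z$ and $a_i$ are all $\Obig(d_i)$, which
suffices. If $d_i|z|\le1$, invert the expansion $\varphi_i(z)=z+a_iz^2+\Obig(d_i^{1+\beta}|z|^{2+\beta})$ and use
$d_i^2|z|\le d_i^{1+\beta}|z|^\beta$.
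\end{proof}

\begin{proposition}\label{prop:model}
Suppose that $\sum_{i<j}d_i^{1+\beta}=\Obig(\eps)$ and $\max_{i\le j}|A_i|=\Obig(\eps)$, where $\eps>0$ is small
enough. Put $L=\eps^{-1/(r+3)}$. Then there is a real polynomial $\Psi_j$ with $\Psi_j(0)=0$, $\Psi_j'(0)=1$, such
that $|\Psi_j(z)-z|\le1$ in the complex disc $|z|\le L$, and
\begin{equation}\label{eq:model}
\Phi_j(z)-\Psi_j(z)=\Obig\Big((1+|z|)^{r+1}\sum_{i<j}d_i^{1+\alpha}\Big),\qquad z\in[-L,L].
\end{equation}
\end{proposition}
\begin{proof}
There are real polynomials $P_i(z)=z+a_iz^2+\sum_{3\le k\le r}\Obig(d_i^{1+\beta})z^k$ such that
\begin{equation}\label{eq:Pi}
\varphi_i(z)-P_i(z)=\Obig\big(d_i^{1+\alpha}(1+|z|)^{r+1}\big),\qquad z\in\R.
\end{equation}
For non-integer $r$ take the Taylor polynomial. For integer $r$ the function $u=\varphi_i^{(r-1)}$ has Zygmund
seminorm $\Obig(d_i^{1+\alpha})$, whence
$$
u(z)-u(0)-z(u(1)-u(0))=\Obig\big(d_i^{1+\alpha}|z|(1+|\log|z||)\big).
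$$
In this case add $(u(1)-u(0))z^r/r!$ to the Taylor polynomial of degree $r-1$, and note that
$u(1)-u(0)=\Obig(d_i^{1+\alpha}|\log d_i|)$.

For complex $0<|z|\le4L$ we have $P_i(z)/z=1+\Obig(\eps L^r)$ and
$$
1/P_i(z)=1/z-a_i+\Obig(d_i^{1+\beta}L^r).
$$
Put $\Psi_{i,k}=P_{k-1}\circ\dots\circ P_i$ for $0\le i\le k\le j$, and let $0<|z|\le3L$. As long as the successive
images of $z$ stay in the disc of radius $4L$, summation gives
$$
1/\Psi_{i,k}(z)=1/z-(A_k-A_i)+\Obig(\eps L^r)=1/z+\Obig(L^{-3}).
$$
This implies $\Psi_{i,k}(z)=z+\Obig(1/L)$, so by induction on $k$ the images do stay in that disc. By Cauchy's
estimate, $\Psi_{i,k}'=\Obig(1)$ for $|z|\le2L$. In the same way, Lemma~\ref{lem:step} gives
$\Phi_i(z)=z+\Obig(1/L)$ on $[-L,L]$. Set $\Psi_j=\Psi_{0,j}$. Now (\ref{eq:model}) follows from (\ref{eq:Pi}) and
the identity
$$
\Phi_j-\Psi_j=\sum_{i<j}\big(\Psi_{i+1,j}\circ\varphi_i\circ\Phi_i-\Psi_{i+1,j}\circ P_i\circ\Phi_i\big).\qedhere
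$$
\end{proof}

\begin{lemma}\label{lem:diff}
Let $F$ be holomorphic and $F(z)-z=\Obig(1)$ in a large disc $|z|\le L$. Then for each fixed $k\ge1$
$$
\sum_{i=0}^k(-1)^{k-i}\binom ki F^i(0)=\Obig(L^{1-k}).
$$
\end{lemma}
\begin{proof}
The sum equals $u_k(0)$, where $u_1=F-\Id$ and $u_{k+1}=u_k\circ F-u_k$. By Cauchy's estimate and induction,
$u_k=\Obig(L^{1-k})$ in the disc $|z|\le2^{1-k}L$.
\end{proof}

\section{Circle diffeomorphisms}

\subsection{Settings and notations}

Let $T$ be $\Lambda^r$-smooth with irrational rotation number $\rho=[k_1,k_2,\dots]$, and let $R_\rho(y)=y+\rho$.
Recall that $q_n\rho-p_n=(-1)^n\Delta_n$ and
$$
\Delta_{n-1}=k_{n+1}\Delta_n+\Delta_{n+1},\qquad \frac1{2q_{n+1}}<\Delta_n<\frac1{q_{n+1}},\qquad
\theta_n\theta_{n+1}<\frac12 .
$$
The inclusion $\rho\in D_\delta$ is equivalent to $\Delta_n^{1+\delta}=\Obig(\Delta_{n+1})$.

Put $T_n=T^{q_n}-p_n$. The {\em fundamental segment} $I_n(x)$ has endpoints $x$ and $T_nx$. We denote
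$$
m_n(x)=|I_n(x)|=(-1)^n(T_nx-x),\qquad l_n=\max m_n,\qquad \omega_n=\int_0^1m_n(x)^\alpha\,dx,
$$
and $J_n(x)=I_n(T_n^{-1}x)\cup I_n(x)$. In this section $n$ is large, and the constants in $\Obig(\cdot)$ may depend
on $T$ and $r$, but not on $n$, the point or the number of iterations.

\subsection{Denjoy's theory}

The following statements are classical for $C^2$-smooth diffeomorphisms (see \cite{H,Y,KT}).

{\bf A}. There is a homeomorphism $\phi$ with $\phi\circ T\circ\phi^{-1}=R_\rho$, unique up to a rotation. We write
$H=\phi^{-1}$.

{\bf B}. The arcs $T^iI_n(x)$, $0\le i<q_{n+1}$, have disjoint interiors on the circle, and the arcs $T^iJ_n(x)$,
$0\le i<q_{n+1}$, cover it.

{\bf C}. For $x'\in J_n(x)$ and $0\le i\le2q_{n+1}$ we have $m_n(x')\asymp m_n(x)$ and
$(T^i)'(x')\,m_n(x)\asymp m_n(T^ix)$.

{\bf D}. The sequence $l_n$ decays exponentially.

It follows from {\bf B} and {\bf C} that
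\begin{equation}\label{eq:omega}
l_n^{1+\alpha}=\Obig(\omega_n),\qquad \omega_n\le l_n^\alpha,\qquad
\sum_{i<q_{n+1}}m_n(T^ix)^{1+\alpha}=\Obig(\omega_n).
\end{equation}
Moreover, if $d=\Obig(m_n(x))$, then
\begin{equation}\label{eq:sums}
\sum_{i<2q_{n+1}}d_i^{1+\beta}=\Obig(l_n^\beta),\qquad \sum_{i<q_{n+1}}d_i^{1+\alpha}=\Obig(\omega_n).
\end{equation}

\subsection{Denjoy-type inequality}

Fix an integer $N\ge(1+\alpha)(r+3)/\gamma$. Let $c_0,\dots,c_N$ be the numbers such that $\sum_ic_iP(i)=P'(0)$ for
all polynomials $P$ of degree at most $N$. In particular, $\sum c_i=0$ and $\sum ic_i=1$. Define the periodic
function
$$
X_n(x)=(-1)^n\sum_{i=0}^Nc_i\,T_n^i(x).
$$
No arithmetic assumption is needed for the next statement.

\begin{proposition}[Denjoy-type inequality]\label{prop:Denjoy}
We have $X_n=m_n(1+\Obig(l_n^\gamma))$ and
$$
(T^j)'(x)\,\frac{X_n(x)}{X_n(T^jx)}=1+\Obig(\omega_n),\qquad 0\le j\le q_{n+1}.
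$$
\end{proposition}

We first prove a rough bound. For $T\in C^3$ it is due to Yoccoz \cite{Y}, with exponent $1/2$, and the second half
of the proof follows his argument.

\begin{lemma}\label{lem:rough}
$m_n(x)g_j(x)=\Obig(l_n^\gamma)$ for $0\le j\le q_{n+1}$, and $T_n'=1+\Obig(l_n^\gamma)$.
\end{lemma}
\begin{proof}
Let $d=\min m_n=m_n(x^*)$. Let $A$ be the maximum of $\frac12d|g_j(x)|$ over all $x$ and $j\le2q_{n+1}$. Suppose
$A>0$, and consider the maps $\Phi_i$ for a pair $(x,j)$ at which it is attained, so that $|A_j|=A$. For $i\le j$ we
have $|\Phi_i''/\Phi_i'|\le2A$ on $\R$. Hence $|\Phi_i(z)|\le(e-1)/(2A)$ at the point $z=1/(2A_j)$. By
Lemma~\ref{lem:step} and (\ref{eq:sums}),
$$
\frac{2A}{e-1}\le\frac1{|\Phi_j(z)|}\le|2A_j-A_j|+\Obig(l_n^\beta A^{-\beta}).
$$
Since $2/(e-1)>1$, this gives $A=\Obig(l_n^\gamma)$.

Any point can be written as $x=T^ix'$ modulo $1$, with $x'\in J_n(x^*)$ and $0\le i<q_{n+1}$. Then
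$m_n(x)\asymp(T^i)'(x')\,d$ and $g_j(x)(T^i)'(x')=g_{i+j}(x')-g_i(x')$, which proves the first estimate. Since
$T_n'(x^*)=1$, we also have
$$
\log T_n'(x)=\log\frac{T_n'(x')}{T_n'(x^*)}+\log\frac{(T^i)'(T_nx')}{(T^i)'(x')}=\Obig(A).\qedhere
$$
\end{proof}

The lemma has two consequences. First, $m_n'=\Obig(l_n^\gamma)$, so
\begin{equation}\label{eq:flat}
m_n(x')=m_n(x)(1+\Obig(l_n^\gamma))\qquad\text{if }x'-x=\Obig(m_n(x)).
\end{equation}
Second, Proposition~\ref{prop:model} applies whenever $d=\Obig(m_n(x))$ and $j\le q_{n+1}$, with
$\eps=l_n^\gamma$ and
$$
L=L_n:=l_n^{-\gamma/(r+3)}.
$$
By (\ref{eq:omega}) and the choice of $N$, we have $L_n^{-N}=\Obig(\omega_n)$.

\begin{proof}[Proof of Proposition~\ref{prop:Denjoy}]
Take $d=m_n(x)$, $L=L_n$, and put $z_i=(T_n^ix-x)/d$ for $0\le i\le N$. By (\ref{eq:flat}),
$z_i=(-1)^ni+\Obig(l_n^\gamma)$, which gives the first claim.

We have $z_i=F^i(0)$, where $F=(-1)^n+T_n'(x)\Phi_{q_n}$. Put $\tilde F=(-1)^n+T_n'(x)\Psi_{q_n}$. Then
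$|\tilde F(z)-z|\le3$ for $|z|\le L$. By (\ref{eq:model}) and (\ref{eq:sums}), the points $\tilde z_i=\tilde F^i(0)$
satisfy $\tilde z_i=z_i+\Obig(\omega_n)$ for $i\le N$.

Let $\xi(t)$ be the polynomial of degree at most $N$ with $\xi(i)=\tilde z_i$. Newton's interpolation formula and
Lemma~\ref{lem:diff} give
$$
\xi(t)=\sum_{k=1}^N\binom tk\Obig(L^{1-k}).
$$
Hence $|\xi(t)|\le L$ in a complex disc $|t|\le cL$, with a constant $c>0$. The function $G=\Psi_j\circ\xi$ is
$\Obig(L)$ in this disc. Therefore on $[0,N]$ it differs from its Taylor polynomial of degree $N$ by
$\Obig(L^{-N})=\Obig(\omega_n)$. Since $G'(0)=\xi'(0)=\sum c_i\tilde z_i$, we obtain
$$
\sum_ic_i\Psi_j(\tilde z_i)=\sum_ic_i\tilde z_i+\Obig(\omega_n).
$$
Using (\ref{eq:model}) once more, we get $\sum c_i\Phi_j(z_i)=\sum c_iz_i+\Obig(\omega_n)$. As $T^j$ commutes with
$T_n$, this reads
$$
\frac{X_n(T^jx)}{(T^j)'(x)\,m_n(x)}=\frac{X_n(x)}{m_n(x)}+\Obig(\omega_n),
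$$
and the second claim follows.
\end{proof}

\subsection{Recursion for the fundamental segments}

\begin{proposition}\label{prop:rec}
There is a constant $C$ such that
\begin{gather}
m_{n+1}(x)/m_n(x)=\theta_n(1+\Obig(l_n^\gamma))+\Obig(\omega_n),\label{eq:rec1}\\
\omega_{n+1}\le(1+Cl_n^\gamma)\,\omega_n\,(\theta_n^2+C\omega_n^2)^{\alpha/2}.\label{eq:rec2}
\end{gather}
\end{proposition}

\begin{remark}
Yoccoz \cite{Y} proved (\ref{eq:rec1}) for integer $r\ge3$ with $l_n^{(r-1)/2}$ in place of
$\omega_n\le l_n^{r-2}$. In (\ref{eq:rec2}) it is important that there is no term linear in $\omega_n/\theta_n$. This
cancellation is akin to the martingale argument of \cite{KO2}.
\end{remark}

\begin{proof}
We omit the index $n$ of $\theta$, $\omega$, $l$. In the coordinate $u=(-1)^n\int_0^xdx/X_n$ the maps $T_n$ and
$T_{n+1}$ take the form $u\mapsto u+U(u)$ and $u\mapsto u-V(u)$, with $U,V>0$. Since $I_{n+1}(x)\subset J_n(x)$,
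Proposition~\ref{prop:Denjoy} and (\ref{eq:flat}) give
$$
U=1+\Obig(l^\gamma),\qquad V=(1+\Obig(l^\gamma))\,m_{n+1}/m_n,\qquad V'=\Obig(\omega).
$$
Start at a point $u_0$. Apply $T_{n+1}$ whenever the current point is $\ge u_0$, and $T_n$ otherwise. The resulting
sequence stays between $T_n^{-1}u_0$ and $T_nu_0$. After $a$ applications of $T_{n+1}$ and $a'$ applications of $T_n$
we therefore have $|a'\Delta_n-a\Delta_{n+1}|\le\Delta_n$ by {\bf A}, and also
$$
a'(1+\Obig(l^\gamma))-a(V(u_0)+\Obig(\omega))=\Obig(1).
$$
Letting $a\to\infty$, we get $V(u_0)=\theta(1+\Obig(l^\gamma))+\Obig(\omega)$. This proves (\ref{eq:rec1}).

Let $\langle\cdot\rangle$ denote the mean with respect to $du$ over $W=[u_0,u_0+U(u_0)]$. We claim that
\begin{equation}\label{eq:mean}
\langle V^\alpha\rangle\le(1+\Obig(l^\gamma))(\theta^2+C\omega^2)^{\alpha/2}.
\end{equation}
Note that $\omega^{1/2}\le l^\gamma$, and fix a large constant $B$. If $\theta\ge\omega^{1/2}$, then
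$V=\theta(1+\Obig(l^\gamma))$. If $\theta\le B\omega$, then $V=\Obig(\omega)$. In both cases (\ref{eq:mean}) holds.

Now let $B\omega<\theta<\omega^{1/2}$. Then $V=\theta(1+w)$, where $w=\Obig(l^\gamma+\omega/\theta)$ and
$|w|\le1/2$. By {\bf A}, the segment $W$ consists of $\lfloor1/\theta\rfloor$ consecutive segments of the form
$[u-V(u),u]$ and a part of one more. The integral of $1/V$ over each of them is $1+\Obig(\omega)$. Hence
$\langle1/(1+w)\rangle=1+\Obig(l^\gamma)$. The expansion
$$
(1+w)^\alpha=1+\alpha\Big(1-\frac1{1+w}\Big)+\Obig(w^2)
$$
now gives $\langle V^\alpha\rangle=\theta^\alpha(1+\Obig(l^\gamma)+\Obig(\omega^2/\theta^2))$, and (\ref{eq:mean})
follows.

By (\ref{eq:flat}) and (\ref{eq:mean}), for every $x$
$$
\int_{I_n(x)}m_{n+1}^\alpha\le(1+\Obig(l^\gamma))(\theta^2+C\omega^2)^{\alpha/2}\int_{I_n(x)}m_n^\alpha .
$$
Sum this over the adjacent segments $I_n(T_n^ix)$, $0\le i<M$, divide by their total length, and let $M\to\infty$. By
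periodicity we obtain (\ref{eq:rec2}).
\end{proof}

\subsection{$C^1$-smoothness and absolute continuity of $\phi$}

We begin with arithmetic. An admissible sequence decays exponentially, because
$$
b_{n+2}/b_n\le(\theta_n+b_n^\alpha)(\theta_{n+1}+b_{n+1}^\alpha)\le3/4
$$
for large $n$. Dividing (\ref{eq:adm}) by $\Delta_{n+1}$, we also get
\begin{equation}\label{eq:ratio}
\frac{b_n}{\Delta_n}=\Obig\Big(\prod_{k<n}\sqrt{1+(b_k^\alpha/\theta_k)^2}\Big).
\end{equation}
The comparison of logarithms in the next proof is borrowed from \cite{Y,KT}.

\begin{lemma}\label{lem:Dioph}
If $0\le\delta<\alpha$, then $D_\delta\subset\HH^1_r$.
\end{lemma}
\begin{proof}
Let $\rho\in D_\delta$ and let $b_n$ be admissible. The sequence $\max\{b_n,\Delta_n\}$ is admissible too, so we may
assume that $\pi_n=\log b_n/\log\Delta_n\in(0,1]$ for large $n$. Fix $\alpha'\in(\delta,\alpha)$.

If $\theta_n\ge b_n^{\alpha'}$, then $b_{n+1}\le b_n\theta_n(1+b_n^{\alpha-\alpha'})$. Hence
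$|\log b_{n+1}|\ge\pi_n|\log\Delta_{n+1}|-b_n^{\alpha-\alpha'}$, and so $\pi_{n+1}\ge\pi_n(1-b_n^{\alpha-\alpha'})$.

If $\theta_n<b_n^{\alpha'}$, then $b_{n+1}\le2b_n^{1+\alpha'}$. The Diophantine condition gives
$\pi_{n+1}\ge\pi_n\big(\frac{1+\alpha'}{1+\delta}-o(1)\big)$.

Since $\pi_n\le1$ and $\sum b_n^{\alpha-\alpha'}<\infty$, the second case occurs only finitely many times. Thus
$b_n^\alpha/\theta_n\le b_n^{\alpha-\alpha'}$ for large $n$.
\end{proof}

\begin{remark}\label{rem:gap}
For every $c>0$ the sequence $b_n=\exp(-c(1+\alpha)^n)$ is admissible. By (\ref{eq:ratio}), $\rho\in\HH^2_r$
therefore implies $\log q_n=o((1+\alpha)^n)$. Take $k_1$ large and $k_{n+1}=\lceil q_n^\alpha/n^2\rceil$ for $n\ge1$.
Then $\sum q_{n+1}/q_n^{r-1}<\infty$. On the other hand, $\log q_{n+1}\ge(1+\alpha)\log q_n-2\log n$, so
$(1+\alpha)^{-n}\log q_n$ stays away from zero, and $\rho\notin\HH^2_r$.
\end{remark}

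\begin{remark}
The class $\HH^1_r$ is larger than $\bigcup_{\delta<\alpha}D_\delta$. Let all partial quotients be equal to $1$,
except for $k_{n_j+1}=\lceil2^{-j}(q_{n_j}/q_{n_{j-1}+1})^\alpha\rceil$ along a sufficiently sparse sequence $n_j$.
Then $\rho\notin D_\delta$ for $\delta<\alpha$. For an admissible sequence, the ratio $b_n/\Delta_n$ grows by at most
a bounded factor over $n_{j-1}\le n<n_j$. Hence $b_n^\alpha/\theta_n=\Obig(2^{-j})$ for $n=n_j-1$. For all other $n$
we have $\theta_n>1/2$. Thus $\rho\in\HH^1_r$.
\end{remark}

\begin{proposition}\label{prop:C1}
If $\rho\in\HH^1_r$, then $\phi$ is a $C^1$-smooth diffeomorphism. If $\rho\in\HH^2_r$, then $\phi$ and $\phi^{-1}$
are absolutely continuous.
\end{proposition}
\begin{proof}
By (\ref{eq:rec2}) and {\bf D}, the sequence
$$
b_n=B\,\omega_n^{1/\alpha}\prod_{k\ge n}(1+Cl_k^\gamma)^{1/\alpha}
$$
is admissible if $B^{2\alpha}\ge C$. Observe that $m_n(H(y))/\Delta_n$ is the difference quotient of $H$ at $y$ with
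step $(-1)^n\Delta_n$. It therefore converges to $H'$ in the sense of distributions.

If $\rho\in\HH^1_r$, then $\sum\omega_n/\theta_n<\infty$. By (\ref{eq:rec1}), the functions $m_n/\Delta_n$ converge
uniformly to a positive continuous function. Thus $H\in C^1$ and $H'>0$.

If $\rho\in\HH^2_r$, then $\omega_n=\Obig(\Delta_n^\alpha)$ by (\ref{eq:ratio}). Put $x=H(y)$ in the last estimate of
(\ref{eq:omega}) and integrate over $y$. We get
$$
q_{n+1}\int_0^1m_n(H(y))^{1+\alpha}dy=\Obig(\Delta_n^\alpha).
$$
So the difference quotients are bounded in $L^{1+\alpha}$, and $H$ is absolutely continuous. Since
$H'(y+\rho)=T'(H(y))H'(y)$, the set $\{H'>0\}$ is $R_\rho$-invariant. It has positive measure, hence full measure.
Therefore $\phi$ is absolutely continuous as well.
\end{proof}

\subsection{$\Lambda^{r-1-\delta}$-smoothness of $\phi$}

\begin{proposition}\label{prop:smooth}
If $\rho\in D_\delta$ and $\sigma=\alpha-\delta>0$, then $\phi\in\Lambda^{1+\sigma}$.
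\end{proposition}
\begin{proof}
By Lemma~\ref{lem:Dioph} and Proposition~\ref{prop:C1}, $H$ is a $C^1$-smooth diffeomorphism. Hence
$m_n\asymp\Delta_n$, and $(T^i)'\asymp1$ uniformly in $i$. We will estimate the differences of $H$ with the steps
$$
t=k\Delta_n,\qquad 1\le k\le k_{n+1}.
$$
Since $\Delta_n\le t<\Delta_{n-1}<1/q_n$, the Diophantine condition gives
\begin{equation}\label{eq:t}
kq_n\le\Delta_n^{-1}=\Obig(t^{-1-\delta}),\qquad k=\Obig(t^{-\delta}),\qquad
\Delta_{n-1}=\Obig(t^{1/(1+\delta)}).
\end{equation}
Put $L=L_{n-1}$ and $S=t^{-\eta}$. We fix $\eta>0$ so small that $\eta(r+1)\le\sigma$ and $S^2\le L$ for large $n$,
which is possible by (\ref{eq:t}). We also fix an integer $M>1+\sigma$ with $\eta(M-1)\ge\alpha$. Then
$S^{1-M}\le t^\alpha=\Obig(t^\sigma/k)$.

Let $x=H(y)$, and consider
$$
F(z)=\frac{T_n(x+tz)-x}{t}.
$$
On $\R$ we have $F(z)-z=\Obig(1/k)$. Apply Proposition~\ref{prop:model} at level $n-1$, with $d=t$ and $j=q_n$. Here
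$F=F(0)+T_n'(x)\Phi_{q_n}$, and by (\ref{eq:t})
$$
\sum_{i<q_n}d_i^{1+\alpha}=\Obig(q_nt^{1+\alpha})=\Obig(t^\sigma/k).
$$
The function $F(0)+T_n'(x)\Psi_{q_n}$ is $\Obig(L)$ in the disc $|z|\le L$. So in the disc $|z|\le S$ it differs from
its Taylor polynomial $P$ of degree $M$ by $\Obig(L(S/L)^{M+1})=\Obig(S^{1-M})$. Consequently,
\begin{equation}\label{eq:FP}
F(z)-P(z)=\Obig\big((1+|z|)^{r+1}t^\sigma/k\big),\qquad z\in[-S,S].
\end{equation}
In particular, $P(z)-z=\Obig(1/k)$ on $[-S,S]$. As the degree of $P$ is bounded, the same estimate holds in the
complex disc $|z|\le S$. It follows that $P'=1+\Obig(1/k)$ and $P^k(z)-z=\Obig(1)$ for $|z|\le S/2$, where $P^k$ is
the $k$th iterate. By Lemma~\ref{lem:diff}, the $M$th difference of the sequence $P^{ik}(0)$, $0\le i\le M$, is
$\Obig(S^{1-M})=\Obig(t^\sigma)$.

The points $F^i(0)$ and $P^i(0)$, $i\le Mk$, stay in a bounded segment. By (\ref{eq:FP}),
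$$
|F^{i+1}(0)-P^{i+1}(0)|\le(1+\Obig(1/k))\,|F^i(0)-P^i(0)|+\Obig(t^\sigma/k),
$$
so $F^i(0)-P^i(0)=\Obig(t^\sigma)$. Finally, $x+tF^{ik}(0)=T_n^{ik}x=H(y+(-1)^nit)$. We conclude that the $M$th
difference of $H$ with step $t$ is $\Obig(t^{1+\sigma})$, uniformly in $y$.

Every segment $[\tau/2,\tau]$ with small $\tau$ contains one of our steps: choose $n$ with
$\Delta_n\le\tau<\Delta_{n-1}$ and $k=\lfloor\tau/\Delta_n\rfloor$. Take $\tau=2^{-\nu-2}$. For frequencies
$2^{\nu-1}\le|\xi|\le2^{\nu+1}$ we then have $1/16\le|t\xi|\le1/2$. Thus the multiplier $(e^{2\pi it\xi}-1)^{-M}$,
multiplied by the $\nu$th Littlewood--Paley cutoff, has a kernel of $L^1$-norm $\Obig(1)$. Hence the $\nu$th block of
$H-\Id$ is $\Obig(2^{-\nu(1+\sigma)})$. So $H$, and with it $\phi$, belongs to $\Lambda^{1+\sigma}$.
\end{proof}

Propositions~\ref{prop:C1} and~\ref{prop:smooth} prove the positive statements of both theorems.

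\section{Counterexamples}

We use successive conjugations, as in the method of D.~Anosov and A.~Katok \cite{AK}. Our conjugacies, however, do
not commute with rational rotations. Instead, we distribute the perturbation along an orbit with weights adapted to
the lengths of the segments.

\subsection{The building block}

Fix smooth functions $\chi_1,\chi_2:\R\to[0,1]$ whose supports are disjoint segments in $(\frac14,\frac34)$, with
$\max\chi_1=1$ and $|{\rm supp}\,\chi_1|\le\int\chi_2$. For a parameter $\lambda>0$ put
$$
v_\lambda=\frac{1+\lambda\chi_1}{1+\lambda'\chi_2},\qquad\text{where}\quad
\lambda'\int\chi_2=\int\frac{\lambda\chi_1}{1+\lambda\chi_1}.
$$
Then $\lambda'\le\min\{\lambda,1\}$, and
$$
\int_0^1\frac{dz}{v_\lambda}=1,\qquad \max v_\lambda=1+\lambda,\qquad \|v_\lambda-1\|_{C^k}=\Obig(\lambda)
\quad\text{for each }k.
$$
There is $c_*=c_*(r)>0$ such that
\begin{equation}\label{eq:moments}
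\int_0^1v_\lambda^\alpha\ge(1+c_*\lambda^2)^{\alpha/2},\qquad
\int_0^1v_\lambda^{-1/2}\le1-c_*\min\{\lambda^2,1\}.
\end{equation}
Indeed, $\int v_\lambda^\alpha-1$ and $2-2\int v_\lambda^{-1/2}$ are the integrals of the non-negative functions
$v_\lambda^\alpha-1+\alpha(v_\lambda^{-1}-1)$ and $(1-v_\lambda^{-1/2})^2$. On the set $\{\chi_1\ge\frac12\}$ both
are $\asymp\lambda^2$ for $\lambda\le1$. For $\lambda\ge1$ they are $\asymp\lambda^\alpha$ and $\asymp1$,
respectively.

Define $h_\lambda$ by $h_\lambda'=v_\lambda\circ h_\lambda$ and $h_\lambda(0)=0$. It is a diffeomorphism of $\R$
equal to the identity outside $[\frac14,\frac34]$. Differentiating the equation, we get
\begin{equation}\label{eq:h}
h_\lambda^{(k)}=\Obig((1+\lambda)^k),\qquad(\log h_\lambda')^{(k)}=\Obig((1+\lambda)^k),\qquad k\ge1.
\end{equation}
The flow of $v_\lambda$ is $\Theta_t(z)=h_\lambda(h_\lambda^{-1}(z)+t)$. For $(1+\lambda)|t|\le1$ it is bounded in
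every $C^k$ on $[-1,2]$. Therefore the function
$$
\psi_t(z)=\Theta_t(z)-z-t=\int_0^t(v_\lambda-1)(\Theta_\tau(z))\,d\tau
$$
satisfies $\|\psi_t\|_{C^k}=\Obig(\lambda|t|)$. It vanishes outside $[\frac14-|t|,\frac34+|t|]$.

\subsection{Successive conjugations}

\begin{proposition}\label{prop:constr}
Let $n_0<n_1<\dots$ and $\lambda_\nu>0$ satisfy
\begin{gather}
\sum_\nu\zeta_\nu<\infty,\quad\text{where }\zeta_\nu=(1+\lambda_\nu)\theta_{n_\nu},\label{eq:i}\\
\lambda_\nu\theta_{n_\nu}=\Obig\Big(\Delta_{n_\nu}^\alpha\prod_{\mu<\nu}(1+c_*\lambda_\mu^2)^{\alpha/2}\Big).
\label{eq:ii}
\end{gather}
Then there is a $\Lambda^r$-smooth circle diffeomorphism $T$ with rotation number $\rho$ for which $H$ is not
Lipschitz if $\sum\lambda_\nu=\infty$, and is singular if $\sum\lambda_\nu^2=\infty$.
\end{proposition}

\begin{proof}
Discarding finitely many terms, we may assume that $\sum\zeta_\nu$ is less than a small constant depending only on
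$r$. Put $Q_\nu=q_{n_\nu+1}$ and $M=\lfloor r\rfloor+1$. Since $Q_{\nu+1}>1/(2\Delta_{n_\nu+1})$, we have
\begin{equation}\label{eq:Q}
(1+\lambda_\nu)Q_\nu\le2\zeta_\nu Q_{\nu+1}.
\end{equation}
We construct smooth circle diffeomorphisms $H_0=\Id$, $H_{\nu+1}=H_\nu\circ K_\nu$, and put
$f_\nu=H_\nu\circ R_\rho\circ H_\nu^{-1}$.

{\em Step 1: definition of $K_\nu$.} Write $n,Q,\lambda,\theta$ for $n_\nu,Q_\nu,\lambda_\nu,\theta_{n_\nu}$, and let
$p=p_{n+1}$, $\tau=Q\rho-p$. Then $Q|\tau|<\theta\le1/16$. The {\em cells} $C_i=[ip/Q,(ip+1)/Q]$, $i\bmod Q$, tile
the circle. Put
$$
\ell_i=|H_\nu(C_i)|,\qquad w_i=\ell_i^{1+\alpha}\Big/\sum_k\ell_k^{1+\alpha},\qquad t_i=Q\tau w_i,
$$
and define $s_0=0$, $s_{i+1}=s_i+\rho-t_i/Q$. Then $s_Q=p$ and $|s_i-ip/Q|\le|\tau|<\theta/Q$. Hence the segment
$C_i'=s_i+Q^{-1}[\frac18,\frac78]$ lies in $C_i$. Set
$$
K_\nu(s_i+z/Q)=s_i+h_\lambda(z)/Q\quad\text{on }C_i',
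$$
and $K_\nu=\Id$ elsewhere. Each cell is invariant under $K_\nu$. Since $|t_i|\le\theta w_i\le1/16$, direct
substitution gives
\begin{equation}\label{eq:KRK}
K_\nu\circ R_\rho\circ K_\nu^{-1}(y)=y+\rho+\psi_{t_i}(z)/Q\qquad\text{for }y=s_i+z/Q\in C_i'.
\end{equation}
Outside the segments $C_i'$ this map coincides with $R_\rho$.

{\em Step 2: geometry of $H_\nu$.} We claim that
\begin{equation}\label{eq:geom}
|(\log H_\nu')^{(k)}|\le(\eta_\nu Q_\nu)^k,\qquad1\le k\le M,
\end{equation}
where $\eta_0=0$ and $\eta_{\nu+1}=C(r)\zeta_\nu\le1$. Indeed,
$\log H_{\nu+1}'=\log H_\nu'\circ K_\nu+\log K_\nu'$. By (\ref{eq:h}), (\ref{eq:geom}) and the chain rule, its $k$th
derivative is $\Obig((1+\lambda)^kQ^k)$, with a constant depending only on $r$. It remains to use (\ref{eq:Q}).

Thus $\log H_\nu'$ varies by at most $\eta_\nu$ on each cell. The function $v=K_\nu'\circ K_\nu^{-1}$ has the same
distribution on each cell as $v_\lambda$ has on $[0,1]$. For $a=\alpha$ or $a=-1/2$ we get
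$$
\int_0^1(H_{\nu+1}')^{1+a}=\int_0^1(H_\nu')^{1+a}v^a=e^{\Obig(\eta_\nu)}\int_0^1(H_\nu')^{1+a}\int_0^1v_\lambda^a .
$$
Similarly, $\max H_{\nu+1}'\ge e^{-\eta_\nu}(1+\lambda)\max H_\nu'$. Since $\sum\eta_\nu<\infty$, for $a=\alpha$ and
$a=-1/2$ we have
\begin{equation}\label{eq:growth}
\int_0^1(H_\nu')^{1+a}\asymp\prod_{\mu<\nu}\int_0^1v_{\lambda_\mu}^a,\qquad
\prod_{\mu<\nu}(1+\lambda_\mu)=\Obig(\max H_\nu').
\end{equation}
Also $\sum_k\ell_k^{1+\alpha}\asymp\Delta_n^\alpha\int_0^1(H_\nu')^{1+\alpha}$. So (\ref{eq:moments}),
(\ref{eq:ii}) and (\ref{eq:growth}) imply
\begin{equation}\label{eq:budget}
\lambda\theta w_i=\Obig(\ell_i^{1+\alpha}).
\end{equation}

{\em Step 3: smoothness of the limit.} Let $u_\nu=f_{\nu+1}-f_\nu$. It vanishes outside the arcs $H_\nu(C_i')$. For
$y\in C_i'$, (\ref{eq:KRK}) gives
$$
u_\nu(H_\nu(y))=H_\nu(y+\rho+\psi_{t_i}(z)/Q)-H_\nu(y+\rho).
$$
Rescale the argument of $H_\nu$ near $C_i$ by $1/Q$, and its value by $\ell_i$. By (\ref{eq:geom}), the resulting map
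and its inverse are bounded in $C^{M+1}$. The same holds near $C_{i+1}$, which contains $y+\rho$. Hence on
$H_\nu(C_i')$
$$
u_\nu^{(k)}=\Obig(\ell_{i+1}\ell_i^{-k}\lambda\theta w_i)\quad(0\le k\le M),\qquad f_\nu'\asymp\ell_{i+1}/\ell_i,
$$
with constants depending only on $r$. In particular $f_{\nu+1}'/f_\nu'=1+\Obig(\zeta_\nu)$. Therefore
$f_\nu'\asymp1$ and $\ell_{i+1}\asymp\ell_i$, uniformly in $\nu$.

Put $\varrho_\nu(x)=H_\nu'(H_\nu^{-1}x)/Q_\nu$, so that $\varrho_\nu\asymp\ell_i$ on $H_\nu(C_i)$. By
(\ref{eq:budget}), (\ref{eq:geom}) and (\ref{eq:Q}), respectively,
$$
u_\nu^{(k)}=\Obig(\varrho_\nu^{\,r-k})\quad(0\le k\le M),\qquad|\varrho_\nu'|\le1,\qquad
\varrho_{\nu+1}\le\varrho_\nu/2 .
$$
It follows that the maps $f_\nu$ converge in $C^1$ to a diffeomorphism $T=R_\rho+\sum u_\nu$.

Consider the $M$th difference of $T$ at $x$ with step $t>0$. Let $\nu_0$ be the first index with
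$\varrho_{\nu_0}(x)\le2Mt$. On $[x,x+Mt]$ we have $\varrho_\nu\ge\varrho_\nu(x)/2$ for $\nu<\nu_0$, and
$\varrho_\nu\le3Mt\,2^{\nu_0-\nu}$ for $\nu\ge\nu_0$. So this difference is
$$
\Obig\Big(t^M\sum_{\nu<\nu_0}\varrho_\nu(x)^{r-M}+t^r\sum_{\nu\ge\nu_0}2^{r(\nu_0-\nu)}\Big)=\Obig(t^r).
$$
Thus $T\in\Lambda^r$.

{\em Step 4: the conjugacy.} We have $\|H_{\nu+1}-H_\nu\|_{C^0}=\Obig(\max\varrho_\nu)$. Hence $H_\nu$ converges
uniformly to a non-decreasing map $H$ with $T\circ H=H\circ R_\rho$, and
\begin{equation}\label{eq:tail}
\|H-H_\nu\|_{C^0}=\Obig(\max H_\nu'/Q_\nu).
\end{equation}
If $H$ were constant on a segment, it would be constant on all its $R_\rho$-translates, which is impossible. So $H$
is a homeomorphism, and $T$ has rotation number $\rho$.

The map $H_\nu^{-1}\circ H$ moves points by at most $\sum_{\mu\ge\nu}1/Q_\mu\le2/Q_\nu$. Therefore $H_\nu(C_i)$ is
contained in the $H$-image of a segment of length $5/Q_\nu$. If $H$ is Lipschitz, then $\max H_\nu'$ is bounded, and
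$\sum\lambda_\nu<\infty$ by (\ref{eq:growth}).

For the same reason $|H(C_i)|=\Obig(\ell_i)$. By the Cauchy--Schwarz inequality, the almost everywhere defined
derivative $H'$ satisfies
$$
\int_0^1\sqrt{H'}\le\sum_i\sqrt{|H(C_i)|/Q_\nu}=\Obig\Big(\int_0^1\sqrt{H_\nu'}\Big).
$$
If $\sum\lambda_\nu^2=\infty$, the right-hand side tends to zero by (\ref{eq:moments}) and (\ref{eq:growth}). Then
$H'=0$ almost everywhere.
\end{proof}

\subsection{Necessity of the arithmetic conditions}

\begin{proof}[End of the proof of Theorem~\ref{th:2}]
Let $b_n$ be admissible with $\sum(b_n^\alpha/\theta_n)^\varkappa=\infty$. Let $n_\nu$ run over the indices $n$ with
$\theta_n\le b_n^{\alpha/2}$. Over the remaining indices, the sum of $b_n^\alpha/\theta_n\le b_n^{\alpha/2}$ is
finite. Put $\lambda_\nu=c_*^{-1/2}b_{n_\nu}^\alpha/\theta_{n_\nu}$, so that $\sum\lambda_\nu^\varkappa=\infty$.
Condition (\ref{eq:i}) holds because $b_n$ decays exponentially, and (\ref{eq:ii}) follows from (\ref{eq:ratio}).
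Proposition~\ref{prop:constr} now provides the required diffeomorphism.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{th:1}]
Let $\rho\notin D_\delta$, $\sigma=\alpha-\delta$ and $s=1+\sigma$. Choose indices $n_\nu$ with
$\theta_{n_\nu}/\Delta_{n_\nu}^\delta\to0$ and with $\sum\theta_{n_\nu}$ small. Put
$\lambda_\nu=\min\{1,\Delta_{n_\nu}^\alpha/\theta_{n_\nu}\}$. Then (\ref{eq:i}) and (\ref{eq:ii}) hold, and
$\lambda_\nu Q_\nu^\sigma\to\infty$.

The map $H_\nu$ depends only on $n_0,\dots,n_{\nu-1}$. So we can take each $n_\nu$ so large that
$\max H_\nu'/Q_\nu\le Q_{\nu-1}^{-s}$, and that on every cell $H_\nu$ is within $Q_\nu^{-s}$ of a polynomial of
degree at most $s$.

Suppose that $H\in\Lambda^s$. By (\ref{eq:tail}), on every cell the function $H_{\nu+1}-H_\nu$ is then within
$\Obig(Q_\nu^{-s})$ of a polynomial of degree at most $s$. This function vanishes on the first eighth of the cell, so
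it is $\Obig(Q_\nu^{-s})$ on the whole cell. On the other hand, $\|h_\lambda-\Id\|_{C^0}\asymp\lambda$ for
$\lambda\le1$. Hence the maximum of $|H_{\nu+1}-H_\nu|$ on $C_i$ is $\asymp\lambda_\nu\ell_i$, and
$\ell_i\ge1/Q_\nu$ for some $i$. Thus $\lambda_\nu=\Obig(Q_\nu^{-\sigma})$, a contradiction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AK} D.~Anosov, A.~Katok, New examples in smooth ergodic theory. Ergodic diffeomorphisms, {\em Trans. Moscow
Math. Soc.} {\bf 23} (1970), 1--35.

\bibitem{EFK} H.~Eliasson, B.~Fayad, R.~Krikorian, Jean-Christophe Yoccoz and the theory of circle diffeomorphisms,
arXiv:1810.07107.

\bibitem{GV} V.~Gelfreich, A.~Vieiro, Interpolating vector fields for near identity maps and averaging,
arXiv:1711.01983; On exponentially accurate approximation of a near the identity map by an autonomous flow,
arXiv:2411.03188.

\bibitem{H} M.~Herman, Sur la conjugaison diff\'erentiable des diff\'eomorphismes du cercle \`a des rotations,
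{\em Publ. Math. IH\'ES} {\bf 49} (1979), 5--233.

\bibitem{H2} M.~Herman, Sur les courbes invariantes par les diff\'eomorphismes de l'anneau, vol.~2,
{\em Ast\'erisque} {\bf 144} (1986).

\bibitem{KO1} Y.~Katznelson, D.~Ornstein, The differentiability of the conjugation of certain diffeomorphisms of the
circle, {\em Ergodic Theory Dynam. Systems} {\bf 9} (1989), 643--680.

\bibitem{KO2} Y.~Katznelson, D.~Ornstein, The absolute continuity of the conjugation of certain diffeomorphisms of
the circle, {\em Ergodic Theory Dynam. Systems} {\bf 9} (1989), 681--690.

\bibitem{KT} K.~Khanin, A.~Teplinsky, Herman's theory revisited, {\em Invent. Math.} {\bf 178} (2009), 333--344;
arXiv:0707.0075.

\bibitem{LW} J.~Li, L.~Wang, On $C^2$ circle diffeomorphisms with rotation numbers of constant type,
arXiv:2610.30750.

\bibitem{SK} Ya.~Sinai, K.~Khanin, Smoothness of conjugacies of diffeomorphisms of the circle with rotations,
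{\em Russian Math. Surveys} {\bf 44} (1989), 69--99.

\bibitem{T} A.~Teplinsky, Herman's theory revisited (extension), arXiv:0707.0078.

\bibitem{TXL} Z.~Tong, S.~Xiao, Y.~Li, Relation between irrationality and regularity for $C^1$ conjugacy of $C^2$
circle diffeomorphisms to rigid rotations, arXiv:2211.01590.

\bibitem{Tr} H.~Triebel, {\em Theory of Function Spaces II}, Birkh\"auser, 1992.

\bibitem{Y} J.-C.~Yoccoz, Conjugaison diff\'erentiable des diff\'eomorphismes du cercle dont le nombre de rotation
v\'erifie une condition diophantienne, {\em Ann. Sci. \'Ecole Norm. Sup.} {\bf 17} (1984), 333--359.

\bibitem{Y2} J.-C.~Yoccoz, Analytic linearization of circle diffeomorphisms, in: {\em Dynamical Systems and Small
Divisors}, Lecture Notes in Math. {\bf 1784}, Springer, 2002, 125--173.

\bibitem{Z} A.~Zygmund, {\em Trigonometric Series}, Cambridge University Press, 1959.

\end{thebibliography}

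\end{document}
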